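\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}

\title{\textbf{\textsc{nilpotent and prime ideals in hopf-galois
extensions over kac algebras}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a Hopf-Galois extension of a semiprime algebra is semiprime
whenever the Hopf algebra is a finite-dimensional Kac algebra. No finiteness
condition is imposed on the base. This answers the question of Cohen and
Fishman on semiprime smash products for Kac algebras. The proof rests on an
operator inequality for the iterated coproducts of the integral. It also gives
the Bergman-Isaacs theorem for actions of Kac algebras, with an optimal
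nilpotency bound.
\end{abstract}

\section*{Introduction}

The subject of this paper is the ring structure of a Hopf-Galois extension
$B \subset A$. When $B$ is the base field, the possible algebras $A$ can
sometimes be listed, as Bichon did for the monomial Hopf algebras \cite{Bi},
extending work of Masuoka \cite{Ma} and Schauenburg \cite{Scha} on the Taft
algebras. Over an arbitrary base one asks which properties pass from $B$ to $A$.
The absence of nilpotent ideals is the most basic one. It does not pass to $A$
if the Hopf algebra is not semisimple, as the trivial Galois object shows.
For a semisimple Hopf algebra $H$, Cohen and Fishman \cite{CF} asked whether
the smash product $B \# H$ is semiprime whenever $B$ is. This is the
semiprimeness problem. It is discussed, with its version for crossed products,
in \cite{BM,Mo,MS,Sk}.

The answer is positive for group algebras, by Fisher and Montgomery \cite{FM},
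and for their duals, by Cohen and Montgomery \cite{CM}. Montgomery and Schneider
\cite{MS} treated the semisolvable Hopf algebras, and Lomp \cite{Lo} showed that
a positive answer is preserved by twisting. The results valid for all semisimple
Hopf algebras in characteristic zero restrict the algebra instead: it satisfies
a polynomial identity in the work of Linchenko and Montgomery \cite{LM}, and has
an Artinian classical quotient ring in that of Skryabin and Van Oystaeyen
\cite{SV}. A companion problem concerns the theorem of Bergman and Isaacs
\cite{BI}: a ring without $|G|$-torsion is nilpotent if its ring of invariants
under the finite group $G$ is nilpotent. Bahturin and Linchenko \cite{BL} showed
that the analogous statement for a Hopf algebra $H$ forces $H$ to be semisimple.
The converse was left open, see \cite{Sk}.

We solve both problems, for all algebras, when $H$ is a Kac algebra, that is, a
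finite-dimensional Hopf $C^*$-algebra. Put $d = \dim H$. If $R$ is an
$H$-module algebra without unit, we prove that
$$(R^H)^m = 0 \quad \Longrightarrow \quad R^{md} = 0.$$
The exponent is optimal, and to our knowledge it is new even for non solvable
finite groups. For an $H$-Galois extension $B \subset A$, we prove that the prime
radical of $A$ is generated by that of $B$, and that if $B$ is prime, then $A$ is
a subdirect product of at most $d$ prime algebras. We also prove that an
$H$-module algebra satisfies a polynomial identity as soon as its invariants do.

The algebras acted upon carry no involution and no norm. Positivity is used only
once, inside the tensor powers of $H$, to show that one explicit element is
invertible. The argument is a noncommutative form of the pigeonhole proof that a
long word in a finite group has a subword with trivial product. The identity that
replaces counting is familiar in subfactor theory as the Markov property of the
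Jones projection.

Our results do not settle the semiprimeness problem for every semisimple Hopf
algebra. We know of no semisimple complex Hopf algebra that is not a Kac algebra,
but whether one exists is a well-known question \cite{An}. We obtain nothing in
positive characteristic. The corresponding question for the Jacobson radical
\cite{LMS} and the incomparability property of \cite{MS} are not treated either.

\medskip

Section 1 collects the facts we need on Hopf-Galois extensions, Kac algebras and
semiprime rings. In Section 2 we prove the inequality and apply it to invariants.
Section 3 is about the nilpotent and prime ideals of a Hopf-Galois extension,
including a result for non semisimple Hopf algebras. Section 4 discusses finite
groups, monomial Hopf algebras and unitary fusion categories, and ends with a
description of what remains to be done.

\medskip

The base field $k$ has characteristic zero, and all Hopf algebras are
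finite-dimensional. Algebras are associative, and unital unless stated otherwise.
Ideals are two-sided unless stated otherwise. For subspaces $U,V$ of an algebra,
$UV$ is the linear span of the products $uv$.

\section{Preliminaries}

\subsection{Hopf-Galois extensions}

Our reference for this subsection is \cite{Mo}. Let $K$ be a Hopf algebra and put
$H = K^*$. A right $K$-comodule algebra $A$ is the same thing as a left
$H$-module algebra, and its coinvariants are the invariants $B = A^H$. One says
that $B \subset A$ is a \textbf{$K$-Galois extension} if the map
$$A \otimes_B A \longrightarrow A \otimes K, \qquad
a \otimes a' \longmapsto a a'_{(0)} \otimes a'_{(1)},$$
is bijective. Smash products $B \# K$, and crossed products $B \#_\sigma K$ with
invertible cocycle, are $K$-Galois extensions of $B$. In a $K$-Galois extension,
every $H$-stable ideal $J$ of $A$ satisfies
$$J = A J^H = J^H A. \leqno(1.1)$$
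The first equality follows from Theorem 8.3.3 of \cite{Mo}, which gives
$A \otimes_B M^H \cong M$ for every left $A \# H$-module $M$. The second is the
same statement for the opposite algebra.

Now let $A$ be any $H$-module algebra. We use the following standard facts.

\noindent
$\bullet$ The algebra $A \# H$ is an $H^*$-module algebra with invariants $A$.
In $A \# H$ we have $h \cdot a = h_{(1)} a S(h_{(2)})$, so any ideal of $A \# H$
meets $A$ in an $H$-stable ideal.

\noindent
$\bullet$ If $I$ is an ideal of $A$, then
$(I:H) = \{a \in A \ | \ H \cdot a \subset I\}$ is the largest $H$-stable ideal
contained in $I$.

\noindent
$\bullet$ The right annihilator of an $H$-stable ideal is $H$-stable, since
$x (h \cdot u) = h_{(2)} \cdot ((S^{-1}(h_{(1)}) \cdot x) u)$.

\noindent
$\bullet$ If $H$ is semisimple, it contains a unique element $e$ with
$he = eh = \varepsilon(h)e$ for all $h \in H$ and $\varepsilon(e) = 1$, the
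\textbf{normalized integral}. We have $e \cdot V = V^H$ for every $H$-module $V$,
and $a \mapsto e \cdot a$ is an $A^H$-bimodule map $A \rightarrow A^H$.

The algebra $A$ is \textbf{$H$-semiprime} if it has no non-zero nilpotent
$H$-stable ideal. It is \textbf{$H$-prime} if $A \not = 0$ and the product of two
non-zero $H$-stable ideals is non-zero. By (1.1), a $K$-Galois extension of a prime
algebra is $H$-prime.

\subsection{Kac algebras}

A \textbf{Kac algebra} is a finite-dimensional complex Hopf algebra $H$ with a
$C^*$-algebra structure for which $\Delta$ is a $*$-homomorphism. It is semisimple,
and its dual is again a Kac algebra. The normalized integral $e$ is a self-adjoint
projection. The Haar state is a positive linear form $\lambda$ on $H$ such that
$$\lambda(1) = 1, \qquad (\lambda \otimes {\rm id})\Delta(h) = \lambda(h) 1
\quad (h \in H), \qquad \lambda(e) = \frac{1}{\dim H}. \leqno(1.2)$$
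It is the normalized trace of the regular representation. See \cite{KP,VD} for
these facts.

\begin{defi}
A Hopf algebra $H$ over $k$ is \textbf{of Kac type} if there exist a subfield
$k_0 \subset k$, a Hopf algebra $H'$ over $k_0$ with $H \cong H' \otimes_{k_0} k$,
and an embedding $k_0 \subset \mathbb C$ such that $H' \otimes_{k_0} \mathbb C$
admits the structure of a Kac algebra.
\end{defi}

A Hopf algebra of Kac type is semisimple, and its dual is of Kac type. Group
algebras are of Kac type, with $k_0 = \mathbb Q$.

\subsection{Semiprime rings}

We write $\mathcal P(A)$ for the \textbf{prime radical} of $A$, the intersection
of its prime ideals. It is the smallest ideal with semiprime quotient. It is also
the set of elements $a$ such that every sequence with $a_0 = a$ and
$a_{i+1} \in a_i A a_i$ is eventually zero. The last description shows that for any
subalgebra $B \subset A$,
$$\mathcal P(A) \cap B \subset \mathcal P(B). \leqno(1.3)$$
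For ideals $U,W$ of a semiprime algebra, $UW = 0$ is equivalent to $WU = 0$. The
next lemma is classical.

\begin{lemm}\label{ring}
Let $B \not = 0$ be a semiprime algebra. Suppose that $B$ does not have $d+1$
non-zero ideals with pairwise zero products. Then $0$ is the intersection of at
most $d$ prime ideals of $B$.
\end{lemm}

\noindent
\textbf{Proof}. Choose non-zero ideals $N_1, \ldots, N_r$ with pairwise zero
products and with $r$ maximal. Then $1 \leq r \leq d$. Let $Q_i \not = B$ be the
annihilator of $N_i$. Suppose that $U,W$ are ideals not contained in $Q_i$, with
$UW \subset Q_i$. Then $UN_i$ and $WN_i$ are non-zero ideals contained in $N_i$,
and $UN_iWN_i \subset UWN_i = 0$. Replacing $N_i$ by these two ideals contradicts
the maximality of $r$. So $Q_i$ is prime. The ideal $Q_1 \cap \ldots \cap Q_r$
annihilates every $N_i$, and hence is zero, again by maximality. $\square$

\section{Invariants}

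This section contains the proof of the following result, on which the rest of the
paper depends.

\begin{theo}\label{inv}
Let $H$ be a Hopf algebra of Kac type and of dimension $d$. Let $A$ be an
$H$-module algebra, let $B = A^H$ and let $m \geq 1$.

\noindent
i) If $R \subset A$ is an $H$-stable subalgebra, not necessarily containing $1$,
then
$$R^{md} \subset A (R^H)^m A.$$
In particular $(R^H)^m = 0$ implies $R^{md} = 0$.

\noindent
ii) If $n = md$ and $N_0, \ldots, N_n$ are left ideals of $B$, then
$$N_0 A N_1 A \cdots A N_n \subset
\sum_{0 \leq i_0 < \cdots < i_m \leq n} A N_{i_0} N_{i_1} \cdots N_{i_m} A.$$

\noindent
iii) If $B$ satisfies a polynomial identity, then so does $A$.
\end{theo}

The first assertion applies to every $H$-module algebra without unit, since one
may adjoin a unit. All three assertions come from one element of $H^{\otimes n}$,
which we now define. For $r \geq 1$, let
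$\Delta^{(r)} : H \rightarrow H^{\otimes r}$ be the iterated coproduct, with
$\Delta^{(1)} = {\rm id}$, and put $e_r = \Delta^{(r)}(e)$.

\begin{defi}
Let $H$ be semisimple and let $n,m \geq 1$. For $0 \leq i < j \leq n$ put
$$p_{ij} = 1^{\otimes i} \otimes e_{j-i} \otimes 1^{\otimes (n-j)}
\in H^{\otimes n}.$$
Let $\mathcal I$ be the set of sequences
$\mathbf i = (i_0, \ldots, i_m)$ with $0 \leq i_0 < \cdots < i_m \leq n$. We put
$$p_{\mathbf i} = p_{i_0 i_1} p_{i_1 i_2} \cdots p_{i_{m-1} i_m}, \qquad
\theta_{n,m} = \sum_{\mathbf i \in \mathcal I} p_{\mathbf i}.$$
\end{defi}

On a tensor product of $n$ modules, $p_{ij}$ projects the factors
$i+1, \ldots, j$ onto their invariants, and $p_{\mathbf i}$ does this for $m$
consecutive blocks of factors. The idempotents attached to overlapping blocks do
not commute in general. Nevertheless their sum can be estimated.

\begin{prop}\label{ineq}
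Let $H$ be a Kac algebra of dimension $d$. In the $C^*$-algebra $H^{\otimes n}$
we have
$$\theta_{n,m} \geq (n+1-md)\, 1.$$
\end{prop}

To prove this we add a tensor factor on the left. For $0 \leq i \leq n$ put
$$q_i = e_{i+1} \otimes 1^{\otimes (n-i)} \in H \otimes H^{\otimes n},$$
and consider the map
$\Lambda = \lambda \otimes {\rm id} : H \otimes H^{\otimes n} \rightarrow
H^{\otimes n}$.

\begin{lemm}\label{proj}
The elements $q_0, \ldots, q_n$ are commuting self-adjoint projections. For
$0 \leq i \leq n$ and $\mathbf i \in \mathcal I$ we have
$$\Lambda(q_i) = \frac{1}{d}\, 1, \qquad
\Lambda(q_{i_0} q_{i_1} \cdots q_{i_m}) = \frac{1}{d}\, p_{\mathbf i}.$$
\end{lemm}

\noindent
\textbf{Proof}. Each $q_i$ is the image of $e$ under a $*$-homomorphism, so it is
a self-adjoint projection. The defining property of $e$ gives
$$(e \otimes 1)\Delta(e) = e \otimes e = \Delta(e)(e \otimes 1).$$
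For $i<j$, we apply the algebra map $\Delta^{(i+1)} \otimes \Delta^{(j-i)}$ to these
equalities and obtain
$$q_i q_j = q_i (1 \otimes p_{ij}) = q_j q_i.$$
By induction on $m$ it follows that
$$q_{i_0} q_{i_1} \cdots q_{i_m} = q_{i_0} (1 \otimes p_{\mathbf i}).
\leqno(2.1)$$
We have $\Lambda(q_0) = \lambda(e) 1$, and for $i \geq 1$, (1.2) gives
$$(\lambda \otimes {\rm id})(e_{i+1}) =
\Delta^{(i)}\big((\lambda \otimes {\rm id})\Delta(e)\big)
= \lambda(e)\, 1^{\otimes i}.$$
Hence $\Lambda(q_i) = d^{-1} 1$ for all $i$. Since
$\Lambda(x(1 \otimes y)) = \Lambda(x)y$, the last formula follows from (2.1).
$\square$

\medskip

\noindent
\textbf{Proof of Proposition \ref{ineq}}. We claim that
$$\sum_{\mathbf i \in \mathcal I} q_{i_0} q_{i_1} \cdots q_{i_m} \ \geq \
q_0 + \cdots + q_n - m\, 1. \leqno(2.2)$$
Both sides belong to the commutative $C^*$-algebra generated by $1$ and the $q_i$,
so it is enough to evaluate them at a character of this algebra. If the character
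takes the value $1$ on exactly $t$ of the $q_i$, the inequality becomes
$\binom{t}{m+1} \geq t-m$. This is clear if $t \leq m$. If $t>m$, it holds because
$\{1, \ldots, t\}$ contains $t-m$ intervals with $m+1$ elements.

Since $\lambda$ is a state, the map $\Lambda$ is positive and unital. We apply it
to (2.2), and Lemma \ref{proj} gives
$$\frac{1}{d}\, \theta_{n,m} \geq \Big(\frac{n+1}{d} - m\Big) 1.$$
This is the required inequality. $\square$

\medskip

We now return to module algebras over $k$. If $V_1, \ldots, V_n$ are subspaces of
an algebra, we write $V_{ij} = V_{i+1} \cdots V_j$ for $i<j$, and $V_{ii} = k1$.

\begin{prop}\label{blocks}
Let $H$ be of Kac type and of dimension $d$, and let $n \geq md$. Then
$\theta_{n,m}$ is invertible in $H^{\otimes n}$. For any $H$-submodules
$V_1, \ldots, V_n$ of an $H$-module algebra, we have
$$V_1 \cdots V_n = \sum_{\mathbf i \in \mathcal I}
V_{0 i_0}\, (V_{i_0 i_1})^H (V_{i_1 i_2})^H \cdots (V_{i_{m-1} i_m})^H\,
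V_{i_m n}.$$
\end{prop}

\noindent
\textbf{Proof}. Take $k_0$ and $H'$ as in Definition 1.1. The element
$\theta_{n,m}$ is defined over $k_0$. Over $\mathbb C$ it is $\geq 1$ by
Proposition \ref{ineq}, and hence invertible. Invertibility in a
finite-dimensional algebra is the non-vanishing of a determinant, so
$\theta_{n,m}$ is invertible over $k_0$, and then over $k$.

Put $M = V_1 \otimes \cdots \otimes V_n$. Then
$M = \theta_{n,m} M = \sum_{\mathbf i} p_{\mathbf i} M$. The multiplication map
$V_{i+1} \otimes \cdots \otimes V_j \rightarrow V_{ij}$ is $H$-linear and onto, so
it maps the image of $e_{j-i}$ onto $(V_{ij})^H$. Hence multiplication maps
$p_{\mathbf i}M$ onto the summand indexed by $\mathbf i$ in the statement.
$\square$

\medskip

\noindent
\textbf{Proof of Theorem \ref{inv}}. Put $n = md$.

i) We apply Proposition \ref{blocks} with $V_1 = \cdots = V_n = R$. We have
$(V_{ij})^H \subset R^H$ for $i<j$, and the assertion follows.

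ii) Put $V_j = AN_j$ for $1 \leq j \leq n$. These are $H$-submodules of $A$,
because $N_j$ consists of invariants. For $i<j$ we have $V_{ij} \subset AN_j$, and
therefore
$$(V_{ij})^H \subset e \cdot (AN_j) = BN_j = N_j.$$
We also have $N_0V_{0i} \subset AN_i$ for $0 \leq i \leq n$. The assertion follows
on multiplying the equality of Proposition \ref{blocks} on the left by $N_0$.

iii) The passage from nilpotency to polynomial identities is due to Bahturin and
Linchenko \cite{BL}, and uses Latyshev's counting argument. We give the proof in
our setting. We choose $m$ so that $B$ satisfies a multilinear identity
$$y_1 \cdots y_m = \sum_{\sigma \in S_m, \ \sigma \not = 1} c_\sigma\,
y_{\sigma(1)} \cdots y_{\sigma(m)}. \leqno(2.3)$$
Let $T$ be the tensor algebra of the free $H$-module with basis
$x_1, \ldots, x_r$. Let $F$ be its quotient by the ideal generated by the relations
(2.3), with $y_1, \ldots, y_m \in T^H$. This ideal is $H$-stable. Since
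$T^H \rightarrow F^H$ is onto, the algebra $F^H$ satisfies (2.3). Any $r$ elements
of $A$ are the images of $x_1, \ldots, x_r$ under an $H$-linear algebra map
$F \rightarrow A$. So it suffices to show that, for $r$ large, the $r!$ monomials
$x_{\pi(1)} \cdots x_{\pi(r)}$, $\pi \in S_r$, are linearly dependent in $F$.

Put $W_\pi = (H \cdot x_{\pi(1)}) \cdots (H \cdot x_{\pi(r)}) \subset F$, a space of
dimension at most $d^r$. Suppose that $\pi(t_1) > \cdots > \pi(t_n)$ for some
$t_1 < \cdots < t_n$. Cutting the product just before each position $t_j$, we write
$W_\pi = UV_1 \cdots V_n$. By Proposition \ref{blocks}, $W_\pi$ is spanned by elements
$ub_1 \cdots b_mu'$, where $u \in UV_{0i_0}$, $b_l \in (V_{i_{l-1}i_l})^H$ and
$u' \in V_{i_mn}$. The indices of the first variables of the blocks
$b_1, \ldots, b_m$ are decreasing. Hence a non trivial permutation of these blocks
gives an element of some $W_{\pi'}$, with $\pi'$ lexicographically smaller than
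$\pi$. By (2.3), $W_\pi$ is contained in the sum of such spaces $W_{\pi'}$.

By induction, every $W_\pi$ is contained in the sum of the $W_{\pi'}$ for which
$\pi'$ has no decreasing subsequence of length $n$. Such a permutation is a union of
$n-1$ increasing subsequences. It is therefore determined by a colouring of its
positions and a colouring of its values with $n-1$ colours. Thus our $r!$ monomials
span a space of dimension at most $d^r(n-1)^{2r}$, which is less than $r!$ for $r$
large. $\square$

\section{Nilpotent and prime ideals}

We come to the main result of the paper.

\begin{theo}\label{main}
Let $K$ be a Hopf algebra of Kac type and of dimension $d$, and let $B \subset A$
be a $K$-Galois extension.

\noindent
i) If $N$ is an ideal of $B$ with $N^t = 0$, then $(ANA)^{(t-1)d+1} = 0$.

\noindent
ii) We have $\mathcal P(A) \cap B = \mathcal P(B)$ and
$\mathcal P(A) = A\mathcal P(B) = \mathcal P(B)A$. In particular $A$ is semiprime
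if and only if $B$ is semiprime.

\noindent
iii) If $P$ is a prime ideal of $A$, then $P \cap B$ is the intersection of at
most $d$ prime ideals of $B$.

\noindent
iv) If $B$ is prime, then $A$ has at most $d$ minimal prime ideals. Their
intersection is zero, and each of them has zero intersection with $B$.
\end{theo}

The Galois condition will be needed only in the last step. Until then $H$ is a
Hopf algebra of Kac type and of dimension $d$, and $A$ is an arbitrary $H$-module
algebra. Each statement about $A^H \subset A$ also applies to the inclusion
$A \subset A \# H$, because $H^*$ is of Kac type. This use of duality follows
\cite{CM,MS}.

\begin{lemm}\label{nil}
i) If $N$ is an ideal of $A^H$ with $N^t = 0$, then $(ANA)^{(t-1)d+1} = 0$.

\noindent
ii) If $N$ is an ideal of $A$ with $N^t=0$, then $N$ is contained in an
$H$-stable ideal $J$ with $J^{(t-1)d+1} = 0$.
\end{lemm}

\noindent
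\textbf{Proof}. i) We may assume that $t \geq 2$. We apply Theorem \ref{inv}.ii
with $m = t-1$ and $N_i = N$ for all $i$. The right hand side is $AN^tA = 0$.
Hence $(NA)^{md}N = 0$, and $(ANA)^{md+1} = 0$.

ii) Apply i) to the action of $H^*$ on $A \# H$. The ideal $\widetilde J$ of
$A \# H$ generated by $N$ satisfies $\widetilde J^{(t-1)d+1} = 0$, and we take
$J = \widetilde J \cap A$. $\square$

\begin{lemm}\label{cut}
If $P$ is a prime ideal of $A$, then $P \cap A^H$ is the intersection of at most
$d$ prime ideals of $A^H$.
\end{lemm}

\noindent
\textbf{Proof}. Put $B = A^H$ and $I = P \cap B$. Let $N_0, \ldots, N_d$ be ideals
of $B$ with $N_iN_j \subset I$ for $i<j$. Theorem \ref{inv}.ii, with $m=1$, gives
$$(AN_0A)(AN_1A) \cdots (AN_dA) \subset P.$$
Since $P$ is prime, one of the $N_i$ is contained in $I$. Taking all the $N_i$
equal shows that $B/I$ is semiprime. The general case shows that $B/I$ satisfies
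the other hypothesis of Lemma \ref{ring}. $\square$

\begin{prop}\label{rad}
The ideal $\mathcal P(A)$ is $H$-stable, and
$\mathcal P(A) \cap A^H = \mathcal P(A^H)$.
\end{prop}

\noindent
\textbf{Proof}. Put $J_0 = (\mathcal P(A) : H)$. Let $J \supset J_0$ be an
$H$-stable ideal which is nilpotent modulo $J_0$. Then $J \subset \mathcal P(A)$,
and hence $J = J_0$. So $A/J_0$ is $H$-semiprime, and by Lemma \ref{nil}.ii it is
semiprime. Therefore $\mathcal P(A) = J_0$.

By Lemma \ref{cut}, every prime ideal of $A$ contains $\mathcal P(A^H)$. Hence
$\mathcal P(A^H) \subset \mathcal P(A) \cap A^H$, and the other inclusion is (1.3).
$\square$

\begin{prop}\label{hprime}
If $A$ is $H$-prime, then it has at most $d$ minimal prime ideals. Their
intersection is zero, and none of them contains a non-zero $H$-stable ideal.
\end{prop}

\noindent
\textbf{Proof}. By Zorn's lemma there is an ideal $\widetilde P$ of $A \# H$ which
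is maximal subject to $\widetilde P \cap A = 0$. If two ideals $U,W$ strictly
contain $\widetilde P$, then $U \cap A$ and $W \cap A$ are non-zero $H$-stable
ideals. Their product is non-zero, so $UW \not\subset \widetilde P$. Thus
$\widetilde P$ is prime. We apply Lemma \ref{cut} to the action of $H^*$ on
$A \# H$ and get $0 = P_1 \cap \ldots \cap P_r$, where the $P_i$ are prime ideals
of $A$ and $r \leq d$. We may assume that no $P_i$ can be omitted. The $P_i$ are
then exactly the minimal prime ideals of $A$.

Let $J \subset P_i$ be an $H$-stable ideal. Its right annihilator is $H$-stable.
It contains $\bigcap_{j \not = i} P_j$, which is non-zero (for $r=1$ this
intersection is $A$). Since $A$ is $H$-prime, $J = 0$. $\square$

\medskip

\noindent
\textbf{Proof of Theorem \ref{main}}. Put $H = K^*$, so that $B = A^H$. Assertions
i) and iii) are Lemma \ref{nil}.i and Lemma \ref{cut}. Assertion ii) follows from
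Proposition \ref{rad} and from (1.1), applied to $J = \mathcal P(A)$. If $B$ is
prime, then $A$ is $H$-prime and Proposition \ref{hprime} applies. For a minimal
prime ideal $P$, the ideal $A(P \cap B)A$ is $H$-stable and contained in $P$, and so
it is zero. This proves iv). $\square$

\medskip

In particular we obtain the answer to the question of Cohen and Fishman for Hopf
algebras of Kac type.

\begin{coro}
Let $H$ be a Hopf algebra of Kac type. Every crossed product $B \#_\sigma H$, with
$B$ semiprime and $\sigma$ invertible, is semiprime. For an $H$-module algebra $A$,
the following assertions are equivalent.

\noindent
1) $A$ is $H$-semiprime.

\noindent
2) $A$ is semiprime.

\noindent
3) $A \# H$ is semiprime.

\noindent
If they hold, then $A^H$ is semiprime, and every non-zero $H$-stable left or right
ideal of $A$ contains a non-zero invariant.
\end{coro}

\noindent
\textbf{Proof}. The statement on crossed products and the equivalence of 2) and 3)
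are special cases of Theorem \ref{main}.ii. The equivalence of 1) and 2) follows from
Lemma \ref{nil}.ii. If $A$ is semiprime, so is $A^H$, by Proposition \ref{rad}. An
$H$-stable one-sided ideal $L$ with $L^H = 0$ satisfies $L^d = 0$ by Theorem
\ref{inv}.i, and hence is zero. $\square$

\medskip

For non semisimple Hopf algebras nilpotent ideals do occur, but they can be
controlled. The reduction to the coradical used in the next proof is standard, see
\cite{MS}.

\begin{coro}\label{corad}
Let $H$ be a Hopf algebra with coradical filtration
$H_0 \subset \cdots \subset H_\ell = H$. Assume that $H_0$ is a Hopf subalgebra of
Kac type. Let $A$ be an $H$-prime $H$-module algebra, for example an $H^*$-Galois
extension of a prime algebra. Then $A$ has at most $\dim H_0$ minimal prime ideals,
and $\mathcal P(A)^{\ell+1} = 0$.
\end{coro}

\noindent
\textbf{Proof}. Since $H$ is finite-dimensional, Zorn's lemma gives an ideal $P$
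which is maximal subject to $(P:H) = 0$. Any strictly larger ideal contains a
non-zero $H$-stable ideal. As $A$ is $H$-prime, it follows that $P$ is prime. Put
$I = (P:H_0)$. Then $A/I$ is $H_0$-prime. By the definition of the coradical
filtration,
$$\Delta^{(\ell+1)}(H) \subset \sum_{i=0}^{\ell}
H^{\otimes i} \otimes H_0 \otimes H^{\otimes (\ell-i)}.$$
Hence $H \cdot I^{\ell+1} \subset I \subset P$, and so
$I^{\ell+1} \subset (P:H) = 0$. By Proposition \ref{hprime}, $A/I$ is semiprime and has
at most $\dim H_0$ minimal prime ideals. Since $I$ is nilpotent,
$I = \mathcal P(A)$, and the result follows. $\square$

\section{Examples}

We first specialize to finite groups, where all our bounds are attained. We then
turn to other Hopf algebras and to fusion categories.

\subsection{Finite groups}

Let a finite group $G$ act on a ring $R$ without $|G|$-torsion, with $R^G = 0$.
Bergman and Isaacs \cite{BI} proved that $R^{|G|} = 0$ if $G$ is solvable. For an
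arbitrary group they obtained a much larger exponent. In characteristic zero the
solvability assumption can be removed.

\begin{coro}
Let $G$ be a finite group acting by automorphisms on a ring $R$, not necessarily
unital, whose additive group is torsion-free. If $(R^G)^m = 0$, then
$R^{m|G|} = 0$.
\end{coro}

\noindent
\textbf{Proof}. The ring $R$ embeds in $R \otimes \mathbb Q$, and
$(R \otimes \mathbb Q)^G = R^G \otimes \mathbb Q$. We apply Theorem \ref{inv}.i with
$H = \mathbb Q[G]$. $\square$

\begin{ex}
{\rm Let $G$ be cyclic of order $d$. Let its generator act on
$R = x\mathbb C[x]/(x^{md})$ by $x \mapsto \zeta x$, where $\zeta$ is a primitive
$d$th root of unity. Then $(R^G)^m = 0$ and $R^{md-1} \not = 0$. So the exponent in
Theorem \ref{inv}.i cannot be lowered.

Now let $G$ be any group of order $d$. It acts on
$B = k[x_g \ | \ g \in G]/(x_g^t \ | \ g \in G)$ by permuting the variables. Put
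$A = B \# k[G]$ and $N = x_1B$. Then $N^t = 0$, while $(ANA)^{(t-1)d}$ contains
$\prod_g x_g^{t-1} \not = 0$. So the exponent in Theorem \ref{main}.i cannot be
lowered either. The bounds in Theorem \ref{main}.iii and iv are attained by the
Galois extensions $k^G \subset k^G \# k[G] \cong M_d(k)$ and $k \subset k^G$
respectively.}
\end{ex}

\subsection{Semisimple and monomial Hopf algebras}

Galindo, Hong and Rowell \cite{GHR} proved that a semisimple complex Hopf algebra
admits the structure of a Kac algebra if its representation category is weakly
group-theoretical. So our results apply to all these Hopf algebras. Our proofs
make no use of such a description, and they apply equally to any Kac algebra
outside this class.

Let $A(\mathbb G)$ be the monomial Hopf algebra attached to a group datum
$\mathbb G = (G,g,\chi,0)$, in the notation of \cite{Bi}, and let $r>1$ be the
order of $\chi(g)$. It is generated by $k[G]$ and an element $x$, with
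$xh = \chi(h)hx$ for $h \in G$ and $x^r = 0$. Its Jacobson radical is generated by $x$,
and the quotient is $k[G]$. Hence $H = A(\mathbb G)^*$ has coradical $k^G$, and
$H_{r-1} = H$. By Corollary \ref{corad}, an $A(\mathbb G)$-Galois extension $A$ of
any prime algebra has at most $|G|$ minimal prime ideals and satisfies
$\mathcal P(A)^r = 0$. If $G$ is abelian and $k$ is algebraically closed, the trivial
Galois object attains both bounds. This particular case is also within reach of the
methods of \cite{MS}.

\subsection{Unitary fusion categories}

The proof of Proposition \ref{ineq} needs neither a fibre functor nor integral
dimensions. Let $\mathcal C$ be a unitary fusion category, and let
$D = \sum_X d_X^2$ be its global dimension. Here $X$ runs over the simple objects and
$d_X$ is the dimension of $X$. For an ind-object $R$ of $\mathcal C$, let
$R^{\rm inv}$ be its isotypic component of type $\mathbf 1$.

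\begin{prop}
Let $R$ be an associative algebra, without unit, in the category of ind-objects
of $\mathcal C$. If $(R^{\rm inv})^m = 0$, then $R^n = 0$ for every integer
$n \geq 1$ with $n+1 > mD$.
\end{prop}

\noindent
\textbf{Proof}. For $U \in \mathcal C$, let $\pi_U$ be the orthogonal projection onto
$U^{\rm inv}$. For all objects $U,U'$ we have
$$(\pi_U \otimes 1)\pi_{U \otimes U'} = \pi_U \otimes \pi_{U'}
= \pi_{U \otimes U'}(\pi_U \otimes 1). \leqno(4.1)$$
Let $V \in \mathcal C$ and $M = V^{\otimes n}$. Define
$p_{ij} = 1^{\otimes i} \otimes \pi_{V^{\otimes (j-i)}} \otimes 1^{\otimes (n-j)}$
in ${\rm End}(M)$, and define $p_{\mathbf i}$ and $\theta_{n,m}$ as before. In the
$C^*$-algebra $\bigoplus_X {\rm End}(X \otimes M)$, let $q_i$ be the projection with
components $\pi_{X \otimes V^{\otimes i}} \otimes 1^{\otimes (n-i)}$. By (4.1), the
$q_i$ commute and satisfy (2.1).

Let ${\rm tr}_X$ be the partial categorical trace over the left factor $X$, and put
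$$\Lambda((T_X)_X) = \frac{1}{D} \sum_X d_X\, {\rm tr}_X(T_X).$$
This map is positive, unital and right ${\rm End}(M)$-linear. The morphism
$d_X\, {\rm tr}_X(\pi_{X \otimes U})$ is the projection of $U$ onto its isotypic
component of type $X^*$. Summing over $X$ gives $\Lambda(q_i) = D^{-1} 1$. We apply
$\Lambda$ to (2.2) and get $\theta_{n,m} \geq (n+1-mD)1$. Thus $M$ is the sum of the
images of the $p_{\mathbf i}$.

If $V$ is a subobject of $R$, the multiplication $M \rightarrow R$ vanishes on each
of these images, because $(R^{\rm inv})^m = 0$. Since $R$ is the union of such
subobjects $V$, we get $R^n = 0$. $\square$

\subsection{The remaining case}

Apart from the semisimplicity of $H$ and $H^*$, Sections 2 and 3 use only the fact
that the $p_{\mathbf i}$ generate $H^{\otimes n}$ as a right ideal for $n \geq md$,
together with the same fact for $H^*$. Any solution of the semiprimeness problem for
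other Hopf algebras must prove a statement of this kind. This is close to a
criterion in \cite{BL}, and it holds over any field.

\begin{prop}
Let $H$ be a semisimple Hopf algebra such that $A \# H$ is semiprime for every
$H$-prime $H$-module algebra $A$. Then for some $n \geq 1$ we have
$$H^{\otimes n} = \sum_{0 \leq i < j \leq n} p_{ij} H^{\otimes n}.$$
\end{prop}

\noindent
\textbf{Proof}. Let $R = \bigoplus_n R_n$ be the quotient of the tensor algebra of
the left regular $H$-module by the ideal generated by the homogeneous invariants
of positive degree. Then $R_n = H^{\otimes n} / \sum p_{ij}H^{\otimes n}$. Suppose that
$R_n \not = 0$ for all $n$. Since each $R_n$ is finite-dimensional, Zorn's lemma gives
an $H$-stable ideal $J$ which is maximal among those containing no $R_n$. As
$R_aR_b = R_{a+b}$, the algebra $A = R/J$ is $H$-prime. The image $A_+$ of
$\bigoplus_{n>0} R_n$ is a non-zero $H$-stable ideal with $e \cdot A_+ = 0$. In
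$A \# H$ we have $hae = (h \cdot a)e$ for $h \in H$ and $a \in A$. Hence $A_+e$ is a
non-zero left ideal of $A \# H$ with square zero, a contradiction. $\square$

\end{document}
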